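\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,hyperref}

\title{Liftability, vanishing and plurigenera in the minimal model program over the Witt vectors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\bW}{\overline{W}}
\DeclareMathOperator{\RH}{RH}
\DeclareMathOperator{\IC}{IC}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Hom}{Hom}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

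\begin{document}

\begin{abstract}
We show that the vanishing theorem of Deligne, Illusie and Raynaud survives the minimal model program.
Start from a log smooth klt pair of relative dimension $n<p-1$ over the ring of Witt vectors.
Then every model obtained by flips and divisorial contractions has a normal Cohen--Macaulay special fiber and satisfies the Kawamata--Viehweg vanishing theorem for $\Z$-divisors.
No resolution of the model is required.
We also give a local criterion for a model constructed in characteristic $p$ to lift.
As an application, we prove that all the plurigenera $P_m$ with $m\geq 2$ are invariant in a smooth projective family of threefolds of general type over the Witt vectors when $p>5$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Let $k$ be an algebraically closed field of characteristic $p>0$ and $W=W(k)$ its ring of Witt vectors.
A normal projective variety over $k$ is called \textit{log liftable} if some log resolution lifts to $W$ together with its exceptional divisor.

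For Du Val del Pezzo surfaces, Kawakami--Nagaoka \cite{KN} showed that this condition rules out pathologies. A log liftable surface of this kind has a counterpart in characteristic zero, and it satisfies the Kodaira vanishing theorem for $\Z$-divisors.
The vanishing comes from the theorems of Deligne--Illusie \cite{DI} and Hara \cite{Hara}, applied on the lifted resolution.

In higher dimensions this argument stops at the first flip.
The liftable smooth variety no longer dominates the new model, and there is no reason for a common resolution to lift.
Yet these models are the singular varieties on which one wants a vanishing theorem.
Their singularities are a further difficulty, since klt singularities need not be Cohen--Macaulay in characteristic $p$ (see \cite{Tot}), and the fibers of a relative canonical model need not be normal (see \cite{Kol23}).

In this paper we prove that liftability of the \emph{initial} pair is enough.
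We work with the following class of models.

\begin{defn}\label{def:neg}
Let $\cX$ be a connected smooth projective $W$-scheme. Let $\Delta\geq 0$ be a $\Q$-divisor with $\lfloor\Delta\rfloor=0$ whose support is simple normal crossing over $W$.
A birational map $\varphi\colon\cX\dashrightarrow\cY$ to a normal projective $W$-scheme is a \textit{negative model} of $(\cX,\Delta)$ if the following hold.
\begin{itemize}
\item $\varphi^{-1}$ is an open immersion on an open set $\cU\subset\cY$ whose complement has codimension at least two.
\item $K_{\cY}+\Delta_{\cY}$ is $\Q$-Cartier, where $\Delta_{\cY}\coloneqq\varphi_*\Delta$.
\item On a common normal model $\cX\xleftarrow{q}\Gamma\xrightarrow{\pi}\cY$, the divisor
\[
E\coloneqq q^*(K_{\cX}+\Delta)-\pi^*(K_{\cY}+\Delta_{\cY})
\]
is effective with support $\pi^{-1}(\cY\setminus\cU)$.
\end{itemize}
\end{defn}

Every finite sequence of $(K_{\cX}+\Delta)$-flips and divisorial contractions gives a negative model by \cite[Lemma 3.38]{KM}.
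If $-(K_{\cX}+\Delta)$ is ample, then every birational contraction with $K_{\cY}+\Delta_{\cY}$ $\Q$-Cartier is a negative model (see Lemma \ref{lem:neg}).

We prove three theorems.
The first holds in every dimension, with a bound on $p$ that is linear in the dimension.

\begin{thm}\label{main}
Let $(\cX,\Delta)$ be as in Definition \ref{def:neg}, of relative dimension $n<p-1$.
Let $\cY$ be a negative model, $Y$ its special fiber, and $D$ a $\Q$-Cartier $\Z$-divisor on $\cY$.
Then the following hold.
\begin{enumerate}
\item[\textup{(1)}] The local rings of $\cY$ are splinters, that is, they split off from all their finite extensions.
\item[\textup{(2)}] $\sO_{\cY}(D)$ is Cohen--Macaulay, and $Y$ is normal and Cohen--Macaulay.
\item[\textup{(3)}] If $D-(K_{\cY}+\Delta_{\cY})$ is ample, then
\[
H^i(\cY,\sO_{\cY}(D))=H^i(Y,\sO_{\cY}(D)|_Y)=0\quad\text{for all } i>0.
\]
\end{enumerate}
\end{thm}

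The second theorem starts from a model constructed in characteristic $p$, and shows that a local condition on it suffices for it to lift.

\begin{thm}\label{lift}
Let $\cX$ be a connected smooth projective $W$-scheme with special fiber $X$, where $p>5$.
Let $A$ be a $\Q$-divisor on $\cX$ which is ample or zero.
Suppose that $K_X+A|_X$ is big with finitely generated section ring, and that its ample model $Y$ is $\Q$-Gorenstein and satisfies Serre's condition $S_3$.
Then $Y$ is the special fiber of a birational contraction $\cX\dashrightarrow\cY$. Moreover, the following hold.
\begin{enumerate}
\item[\textup{(1)}] If $A=0$, then $\cY$ is the canonical model of $\cX$ over $W$.
\item[\textup{(2)}] If $A$ is ample, then $\cY$ is a negative model of $(\cX,0)$. In particular, Theorem \ref{main} applies to it when $\dim X<p-1$.
\end{enumerate}
\end{thm}

For threefolds, both the finite generation and the condition $S_3$ are known.
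We can then treat the canonical model as well, although it is not a negative model in general.
This gives Siu's theorem \cite{Siu} for threefolds over $W$.

\begin{thm}\label{pluri}
Let $\cX$ be a connected smooth projective $W$-scheme of relative dimension three, where $p>5$.
Suppose that one of its two fibers is of general type.
Then the restriction
\[
H^0(\cX,\sO_{\cX}(mK_{\cX}))\longrightarrow H^0(X,\sO_X(mK_X))
\]
is surjective for every $m\geq 2$.
In other words, the two fibers have the same plurigenera $P_m$ for every $m\geq 2$.
\end{thm}

\begin{rem}
The case $m=1$ has to be excluded.
Let $G=(\Z/p\Z)^2$ act freely on a smooth complete intersection threefold of large degree over $W$, as in the Godeaux--Serre construction, and let $\cX$ be the quotient.
For $i=1,2$ we have $h^i(X,\sO_X)=\dim H^i(G,k)=i+1$, whereas these numbers vanish on the generic fiber.
Since $\chi(\sO)$ is constant, $P_1$ jumps by one.
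\end{rem}

\begin{rem}
We do not prove that flips exist in higher dimensions.
Theorem \ref{main} concerns a given model, and from dimension four on, the finite generation and the condition $S_3$ in Theorem \ref{lift} are hypotheses.
\end{rem}

\subsection{Structure of the paper}
Section \ref{sec:pre} collects what we need on models, tame covers, and absolute integral closures.

In Section \ref{sec:IC}, we replace a liftable resolution by an arbitrary normal scheme $\Gamma$ dominating both $\cX$ and $\cY$.
On $\Gamma$ we use the complex $Q_\Gamma$ that the $p$-adic Riemann--Hilbert functor attaches to the intersection complex of the generic fiber.
It satisfies Kodaira vanishing, however bad the singularities and the reduction of $\Gamma$ are.
On the other hand, the cohomology of the special fiber of $\cX$ injects into that of $Q_\Gamma$.
For this we combine the topological trace with the integral Hodge--Tate decomposition on $\cX$.
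The latter loses a factor of valuation $n/(p-1)$, which explains the bound on $p$.

In Section \ref{sec:main}, we play these two properties against each other through the Serre duality on $\cY$ and obtain Theorem \ref{main}.
Section \ref{sec:lift} contains the proof of Theorem \ref{lift}. We first lift $Y$ over its strongly $F$-regular locus and then extend the lifting.
In Section \ref{sec:pluri}, we prove Theorem \ref{pluri}, using that a birational morphism of threefolds is semismall away from finitely many points.

\subsection{Related results}
Log liftability was used to prove vanishing theorems on surfaces in \cite{CTW,ABL,KN}.
Jiang \cite{Jiang} proved the Kawamata--Viehweg vanishing theorem for threefolds of Fano type in sufficiently large characteristic.
Hacon--Witaszek \cite{HW} showed, assuming resolution of singularities in dimension four, that liftability of threefolds is stable under the minimal model program.

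Invariance of sufficiently divisible plurigenera was studied for surfaces by Egbert--Hacon \cite{EH}, and for threefolds under additional hypotheses by Bernasconi--Brivio--Stigant \cite{BBS}.
Examples where invariance fails are given in \cite{Bri,Kol23}.

Our method rests on the work of Bhatt \cite{Bha} and on the Riemann--Hilbert functor of Bhatt--Lurie.
The image of the intersection complex under this functor was used to study test ideals in \cite{BMP2}.
Yoshikawa \cite{Yos} proved global $+$-regularity for unramified lifts of smooth Fano hypersurfaces, under a bound on $p$ of the same kind as ours and when $p$ does not divide the degree. See \cite{IY} for perfectoid splitting and Kodaira vanishing.
The first half of Section \ref{sec:lift} combines the iteration of Siu and P\u{a}un \cite{Siu,Paun} with the lifting of stable sections from \cite{BMP}.

\subsection{Notation}
Schemes over $W$ are flat, and we choose canonical divisors on birational models and covers by means of one rational top form.
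A birational map is a \textit{birational contraction} if its inverse contracts no divisor.
We also use the following notation:
\begin{itemize}
\item $\bW$: the integral closure of $W$ in an algebraic closure of $W[1/p]$.
\item $T/p$ and $T_\eta$: the reduction modulo $p$ and the geometric generic fiber of a scheme $T$ over $W$ or $\bW$.
\item $T^+$: an absolute integral closure of an integral scheme $T$.
\item $\IC_Z$: the intersection complex of a variety $Z$ with $\FF_p$-coefficients, normalized to be perverse.
\item $\tau(Y,B)$: the test ideal of a pair over $k$.
\end{itemize}
An element of a $\bW$-module is \textit{almost zero} if the maximal ideal of $\bW$ kills it.
We often write a divisor for its sheaf and omit pullbacks.

\section{Preliminaries}\label{sec:pre}

\subsection{Models and tame covers}

\begin{lem}\label{lem:neg}
Let $(\cX,\Delta)$ be as in Definition \ref{def:neg}, $A$ an ample $\Q$-divisor on $\cX$, and $\cX\dashrightarrow\cY$ a birational contraction to a normal projective $W$-scheme.
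Suppose that $K_{\cY}+\Delta_{\cY}$ and $A_{\cY}$ are $\Q$-Cartier and that
$q^*(K_{\cX}+\Delta+A)\geq\pi^*(K_{\cY}+\Delta_{\cY}+A_{\cY})$.
Then $\cY$ is a negative model of $(\cX,\Delta)$.
\end{lem}
\begin{proof}
Let $\Gamma$ be the normalized graph.
The divisor $F\coloneqq\pi^*A_{\cY}-q^*A$ is $\pi$-exceptional and $-F$ is $\pi$-ample.
By the negativity lemma, $F$ is effective, its support is a union of fibers, and $\pi$ is an isomorphism over $\cU\coloneqq\cY\setminus\pi(\Supp F)$.
Since $E$ is $\pi$-exceptional and $E\geq F$, the two divisors have the same support.
The birational morphism $\cU\to\cX$ contracts no divisor and $\cX$ is regular, so it is an open immersion.
\end{proof}

We call a finite extension of the function field of $\cX$ \textit{tame} if it is Galois of degree prime to $p$ and unramified at the generic point of the special fiber $X$.
A compositum of tame extensions is tame.

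\begin{lem}\label{lem:tame}
Let $(\cX,\Delta)$ be as in Definition \ref{def:neg}.
\begin{enumerate}
\item[\textup{(1)}] For every $r$ prime to $p$, there is a tame extension in which the normalization $f\colon\cX'\to\cX$ is smooth over $W$ and satisfies
$K_{\cX'}\geq f^*(K_{\cX}+(1-\frac1r)\lceil\Delta\rceil)$.
\item[\textup{(2)}] Let $\Gamma$ be a normal projective birational model of $\cX$. Let $N_*$ be a Cartier divisor and $N'$ a $\Q$-Cartier $\Q$-divisor on $\Gamma$, and assume that $X$ appears as a divisor on $\Gamma$ and is a component of neither.
Then there are $t\in\Q$ arbitrarily close to $1$ such that $N_*+t(N'-N_*)$ becomes Cartier on the normalization of $\Gamma$ in a tame extension.
\end{enumerate}
\end{lem}
\begin{proof}
(1): This is Kawamata's covering trick (see \cite[Section 3]{EV}).
It works over $W$, because the auxiliary very ample divisors can be chosen general on $X$ and then lifted.

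(2): If $a(N'-N_*)$ is Cartier, we take $t$ in the dense set $a\Z_{(p)}$.
The resulting divisor $N$ has Cartier index $r$ prime to $p$.
Cover $\Gamma$ by finitely many open sets which contain the generic point of $X$ and on which $rN$ is principal.
Adjoining $r$-th roots of the local equations gives the extension.
\end{proof}

The next lemma is a standard statement of Grothendieck--Lefschetz type.

\begin{lem}\label{lem:depth}
Let $\cY$ be a normal projective $W$-scheme with special fiber $Y$, and $\cF$ a reflexive sheaf on $\cY$.
Let $S\subset Y$ be closed of codimension at least three, and $\cG$ a coherent sheaf on $Y$ of depth at least three at every point of $S$.
If $\cF/p\cong\cG$ outside $S$, then $\cF/p\cong\cG$.
\end{lem}
\begin{proof}
We have an injection $\cF/p\to\cG$. Suppose that $z$ is a generic point of the support of its cokernel, and localize at $z$.
Then $H^2_z(\cF/p)=H^2_z(\cG)=0$, so $p$ acts surjectively on $H^2_z(\cF)$.
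This module is finitely generated by Grothendieck's finiteness theorem, and hence it is zero.
As $H^1_z(\cF)=0$, we get $H^1_z(\cF/p)=0$.
But $H^1_z(\cF/p)$ is the cokernel, a contradiction.
\end{proof}

\subsection{Absolute integral closures}

\begin{thm}[{\cite{Bha}, see also \cite[Section 3]{BMP}}]\label{thm:bhatt}
Let $T$ be an integral projective scheme of relative dimension $d$ over $W$ or $\bW$.
\begin{enumerate}
\item[\textup{(1)}] $H^i_z(\sO_{T^+}/p)=0$ for every closed point $z\in T$ and $i<d$.
\item[\textup{(2)}] If $L$ is a big and semiample line bundle on $T$, then $H^i(T^+/p,L^{-1})=0$ for $i<d$. In particular, $H^d(T^+,L^{-1})$ has no $p$-torsion.
\end{enumerate}
\end{thm}

\begin{thm}[{Bhatt--Lurie, see \cite[Section 3]{Bha}}]\label{thm:RH}
For projective flat $\bW$-schemes $T$, there is an exact functor $\RH$ from $D^b_c(T_\eta,\FF_p)$ to the almost derived category of $\sO_T/p$-modules with the following properties.
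\begin{enumerate}
\item[\textup{(1)}] $\RH$ commutes with proper pushforward and preserves $D^{\geq0}$.
\item[\textup{(2)}] $\RH(\FF_p)=R\nu_*(\sO^+/p)$, where $\nu$ is the specialization map from the adic generic fiber. In particular, there is a map $\sO_T/p\to\RH(\FF_p)$, functorial in $T$.
\item[\textup{(3)}] If $T$ is integral, the colimit of $\RH(g_*\FF_p)$ over the finite covers $g$ of $T$ dominated by $T^+$ is $\sO_{T^+}/p$.
\end{enumerate}
\end{thm}

The following is the only place where the bound $n<p-1$ enters.
It is a consequence of the integral Hodge--Tate decomposition (compare \cite{Min}).

\begin{lem}\label{lem:HT}
Let $\cX$ be a smooth projective $W$-scheme of relative dimension $n<p-1$ and $M$ a line bundle on it.
Then no nonzero class in $H^i(X,M)$ becomes almost zero in $H^i(\cX_{\bW},\RH(\FF_p)\otimes M)$.
\end{lem}
\begin{proof}
Let $\mathfrak X$ be the $p$-adic completion of $\cX_{\bW}$. Put $P\coloneqq R\nu_*\widehat{\sO}^+$ and $\widetilde\Omega\coloneqq L\eta_{\zeta_p-1}P$.
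By \cite[Theorem 8.3 and Proposition 8.15]{BMS}, $\widetilde\Omega$ is a commutative algebra in $D(\sO_{\mathfrak X})$ whose cohomology is the exterior algebra on $\Omega^1_{\mathfrak X}$. Moreover, $\tau_{\leq1}\widetilde\Omega$ is a shift of the completed cotangent complex of $\mathfrak X$ over $W$.
This truncation splits because $\mathfrak X$ is a base change from $W$.
Since $n<p$, antisymmetrization as in \cite{DI} decomposes $\widetilde\Omega$.
Hence $\sO_{\mathfrak X}\to\widetilde\Omega$ has a retraction.

The complex $P$ is almost concentrated in degrees $[0,n]$.
By \cite[Lemma 6.9]{BMS}, there is thus an almost map $P\to\widetilde\Omega$ whose composite with $\widetilde\Omega\to P$ is $(\zeta_p-1)^n$.
Reducing modulo $p$, we see that multiplication by $(\zeta_p-1)^n$ on $H^i(X,M)\otimes_k\bW/p$ almost factors through $H^i(\RH(\FF_p)\otimes M)$.
The valuation of $(\zeta_p-1)^n$ is $n/(p-1)$ times that of $p$, so the assertion follows.
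\end{proof}

\section{The intersection complex}\label{sec:IC}
For an integral projective $\bW$-scheme $T$ of relative dimension $n$, we put
\[
Q_T\coloneqq\RH(\IC_{T_\eta})[-n].
\]
The map $\FF_p[n]\to\IC_{T_\eta}$ induces $\sO_T/p\to Q_T$.
For a $W$-scheme $\Gamma$ with $\Gamma_\eta$ integral, $Q_\Gamma$ stands for $Q_{\Gamma_{\bW}}$.

We begin with a Kodaira type vanishing, which we deduce from Theorem \ref{thm:bhatt}.
The comparison of perverse sheaves with $T^+$ in the proof is taken from \cite[Section 3]{Bha}.

\begin{prop}\label{prop:kod}
Let $T$ be a projective flat $\bW$-scheme and $N$ a line bundle with $N^{-1}$ ample.
\begin{enumerate}
\item[\textup{(1)}] If $\cF\in{}^pD^{\geq0}_c(T_\eta,\FF_p)$, then $H^i(T,\RH(\cF)\otimes N)$ is almost zero for $i<0$.
\item[\textup{(2)}] Suppose that $T$ is integral of relative dimension $n$. If a class in $H^n(T/p,N)$ vanishes in $H^n(T^+/p,N)$, then it is almost zero in $H^n(T,Q_T\otimes N)$.
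\end{enumerate}
\end{prop}
\begin{proof}
Write $h^i(\cF)\coloneqq H^i(T,\RH(\cF)\otimes N)$.
Let $\cF$ be a simple perverse sheaf with support of dimension $d$, and let $Z\subset T$ be the closure of the support.
Let $j$ be a geometric generic point of $Z$.
The local rings of $Z^+$ are strictly henselian with algebraically closed fraction field.
Hence $Rj_*\FF_p$ is the colimit of $g_*\FF_p$ over the finite covers $g\colon Z'\to Z$.
A nonzero functional on the generic stalk of $\cF$ gives a map $\cF\to Rj_*\FF_p[d]$, which factors through a finite level since $\cF$ is constructible.
For all large $g$ we thus get compatible maps
\begin{equation}\label{eq:emb}
\cF\longrightarrow g_*\FF_p[d]\longrightarrow g_*\IC_{Z'_\eta}.
\end{equation}
The composite is generically nonzero, so it is an injection of perverse sheaves.

Suppose that $h^{i-1}$ almost vanishes on ${}^pD^{\geq0}_c$.
Applying this to the cokernel, we see that the composite \eqref{eq:emb} is almost injective on $h^i$.
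Passing to the colimit and using Theorem \ref{thm:RH} (3), we conclude that
\begin{equation}\label{eq:inj}
h^i(\cF)\longrightarrow H^{i+d}(Z^+/p,N)\quad\text{is almost injective.}
\end{equation}

We prove (1) by ascending induction on $i$, the case $i<-\dim T_\eta$ being clear.
By the induction hypothesis, $h^i$ almost vanishes on ${}^pD_c^{\geq1}$. So it suffices to treat a simple perverse sheaf.
For $i<0$, this case follows from \eqref{eq:inj} and Theorem \ref{thm:bhatt} (2).

For (2), we use \eqref{eq:inj} with $i=0$, $\cF=\IC_{T_\eta}$, and the identity as the functional.
The composite $\FF_p[n]\to\cF\to g_*\FF_p[n]$ is the natural map, because it is so at the generic point.
This gives the assertion.
\end{proof}

Next, we show that the fundamental class of a model survives in $Q_\Gamma$.

\begin{prop}\label{prop:surv}
Let $\cX$ be a connected smooth projective $W$-scheme of relative dimension $n<p-1$, and $\cX\dashrightarrow\cY$ a birational contraction to a normal projective $W$-scheme.
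Let $\cX'$ be the normalization of $\cX$ in a tame extension, and suppose that $\cX'$ is smooth over $W$.
Let $q\colon\Gamma\to\cX'$ be a normal projective birational model with a morphism $\pi\colon\Gamma\to\cY$ such that pullback of forms maps $\omega_{\cY}$ to $q^*\omega_{\cX'}$.

If $\xi\in H^n(Y,\omega_{\cY}/p)$ has nonzero trace in $k$, then its image in $H^n(Q_\Gamma\otimes q^*\omega_{\cX'})$ is not almost zero.
\end{prop}
\begin{proof}
The special fiber $Y$ is irreducible and birational to $X$.
Take a common open subset of $\cX$ and $\cY$ which meets $Y$ and over which $\Gamma=\cX'$ is finite \'etale. Let $z$ be a closed point of $Y$ in it.
The map $H^n_z(\omega_{\cY}/p)\to H^n(Y,\omega_{\cY}/p)$ is surjective, since by duality this says that a map $\omega_{\cY}/p\to\omega_Y$ is determined by its stalk at $z$.

Represent $\xi$ by a class supported at $z$, and pull this class back to the preimage of $z$ in the special fiber $X'$ of $\cX'$.
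We obtain $\xi'\in H^n(X',\omega_{X'})$ with $\pi^*\xi=q^*\xi'$ in $H^n(\Gamma/p,q^*\omega_{\cX'})$.
The trace of $\xi'$ is $\deg(\cX'/\cX)$ times that of $\xi$, so $\xi'\neq0$.

Since $\cX'_\eta$ is smooth and $\IC_{\Gamma_\eta}$ is self-dual, the map $\FF_p[n]\to Rq_*\IC_{\Gamma_\eta}$ has a Verdier dual $Rq_*\IC_{\Gamma_\eta}\to\FF_p[n]$.
Their composite is an endomorphism of the constant sheaf which is generically the identity, so it is the identity.
Hence $\RH(\FF_p)$ on $\cX'_{\bW}$ is a direct summand of $Rq_*Q_\Gamma$.
The assertion now follows from the projection formula and Lemma \ref{lem:HT}.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec:main}
In this section we keep the notation of Theorem \ref{main}.
We first factor the Serre duality pairing of $\cY$ through an anti-ample line bundle.

\begin{lem}\label{lem:N}
Suppose that $D-(K_{\cY}+\Delta_{\cY})$ is ample.
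Then there are $\cX'\xleftarrow{q}\Gamma\xrightarrow{\pi}\cY$ as in Proposition \ref{prop:surv} and a Cartier divisor $N$ on $\Gamma$ such that $-N$ is ample and
\[
\pi^*(K_{\cY}+\Delta_{\cY}-D)\ \leq\ N\ \leq\ q^*K_{\cX'}-\pi^*D.
\]
In particular, pullback gives maps
\begin{equation}\label{eq:maps}
\sO_{\cY}(K_{\cY}-D)\to\pi_*\sO_\Gamma(N),\qquad
\sO_{\cY}(D)\to\pi_*\sO_\Gamma(q^*K_{\cX'}-N),
\end{equation}
whose product is compatible with $\omega_{\cY}\to\pi_*q^*\omega_{\cX'}$.
\end{lem}
\begin{proof}
As $Y$ is principal, we may assume that it is a component of neither $D$ nor $K_{\cY}$.
By the flattening theorem of Raynaud--Gruson, there is an ideal $I$ on $\cY$, trivial on $\cU$, whose normalized blow-up $\pi_0\colon\Gamma_0\to\cY$ has a morphism $q_0$ to $\cX$ and makes $\sO_{\cY}(D)$ invertible modulo torsion.
Write $\sO(M)$ for this invertible sheaf, with $M=\pi_0^*D$ over $\cU$, and write $I\sO_{\Gamma_0}=\sO(-F)$.

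Choose $r$ prime to $p$ so that $1-\frac1r$ exceeds all the coefficients of $\Delta$, and put
\[
N_1\coloneqq\pi_0^*(K_{\cY}+\Delta_{\cY}-D),\qquad
N_2\coloneqq q_0^*\bigl(K_{\cX}+(1-\tfrac1r)\lceil\Delta\rceil\bigr)-\pi_0^*D .
\]
By Definition \ref{def:neg}, the divisor $G\coloneqq N_2-N_1$ is effective with support
$\pi_0^{-1}(\cY\setminus\cU)\cup q_0^{-1}(\Supp\Delta)$. This set contains $\Supp F$.
For $0<\epsilon'\ll\epsilon\ll1$, the divisor $N'\coloneqq N_1+\epsilon F+\epsilon'G$ is anti-ample, and both $N'-N_1$ and $N_2-N'$ are effective with support $\Supp G$.

Outside $\Supp G$, the divisor $N'$ agrees with the Cartier divisor $N_*\coloneqq q_0^*K_{\cX}-M$.
Hence $N\coloneqq N_*+t(N'-N_*)$ is anti-ample and satisfies $N_1\leq N\leq N_2$ for $t$ close to $1$.
Choose $t$ as in Lemma \ref{lem:tame} (2), and let $\cX_1\to\cX$ be the cover in Lemma \ref{lem:tame} (1).
Let $\Gamma$ be the normalization of $\Gamma_0$ in the compositum of the two tame extensions.
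Then $N$ is Cartier on $\Gamma$, and the inequalities hold with $\cX'\coloneqq\cX_1$.

The morphism $q\colon\Gamma\to\cX'$ obtained in this way need not be birational. It is generically finite of degree prime to $p$, and \'etale over the generic point of $X'$.
Proposition \ref{prop:surv} holds for such $q$ as well, and we use it in this generality.
Indeed, $\Gamma_\eta$ is integral because $\Gamma$ has a smooth $W$-point. The equality $\pi^*\xi=q^*\xi'$ is obtained as before, over an open set where both covers are finite \'etale. Finally, the composite $\FF_p[n]\to Rq_*\IC_{\Gamma_\eta}\to\FF_p[n]$ is now multiplication by the unit $\deg q$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
(1): Let $f\colon\cY'\to\cY$ be a finite surjection from a normal integral scheme.
Take a globally generated Cartier divisor $H$ with $H-(K_{\cY}+\Delta_{\cY})$ ample.
It suffices to show that the evaluation at $1$,
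\[
\mathrm{ev}\colon\Hom(f_*\sO_{\cY'},\sO_{\cY}(H))\longrightarrow H^0(\cY,H),
\]
is surjective.
For a coherent sheaf $\cG$ on $\cY$ we have $\Hom(\cG,\omega_{\cY})=\Hom_W(H^n(\cY,\cG),W)$.
Hence $\mathrm{ev}$ is the $W$-dual of
\[
f^*\colon H^n(\cY,K_{\cY}-H)\longrightarrow H^n(\cY',f^*(K_{\cY}-H)).
\]
Suppose that $\mathrm{ev}$ is not surjective.
Then there are $x\in H^n(\cY,K_{\cY}-H)$ and $s\in H^0(\cY,H)$ such that the trace of $sx$ is a unit, while $f^*x$ is divisible by $p$ modulo torsion.

Apply Lemma \ref{lem:N} with $D=H$.
Since $\Delta_{\cY}\geq0$, the pullback of $x$ to $H^n(\Gamma^+,N)$ factors through $f^*x$.
This group is torsion free by Theorem \ref{thm:bhatt} (2), so $x$ vanishes in $H^n(\Gamma^+/p,N)$.
By Proposition \ref{prop:kod} (2), it is almost zero in $H^n(Q_\Gamma\otimes N)$.
Multiplying by $s$ through \eqref{eq:maps}, we find that $sx$ is almost zero in $H^n(Q_\Gamma\otimes q^*\omega_{\cX'})$.
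This contradicts Proposition \ref{prop:surv}.

\medskip
(2): We work near a closed point $z$.
A splitting of $\sO_{\cY}\to f_*\sO_{\cY'}$ also splits $\sO_{\cY}(D)\to f_*\sO_{\cY'}(f^*D)$, as one checks in codimension one.
For large $f$, the divisor $f^*D$ is principal over a neighborhood of $z$.
Hence $H^i_z(\sO_{\cY}(D)/p)$ injects into $H^i_z(\sO_{\cY^+}/p)$, which vanishes for $i<n$ by Theorem \ref{thm:bhatt} (1).
Thus $\sO_{\cY}(D)$ is Cohen--Macaulay, and so is $Y$.

The pair $(\cX,X+\Delta)$ is plt and $E\geq0$, so $(\cY,Y+\Delta_{\cY})$ is plt.
Localizing at points of codimension two and using \cite[Theorem 2.31]{Kol13}, we see that $Y$ is regular in codimension one.
Therefore $Y$ is normal.

\medskip
(3): By (2), the cup product
\[
H^{n-i}(Y,\sO_{\cY}(K_{\cY}-D)/p)\times H^i(Y,\sO_{\cY}(D)/p)\longrightarrow H^n(Y,\omega_{\cY}/p)=k
\]
is a perfect pairing.
Take classes $x$ and $y$ in the two factors, with $i>0$, and apply Lemma \ref{lem:N}.
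By Proposition \ref{prop:kod} (1), the image of $x$ in $H^{n-i}(Q_\Gamma\otimes N)$ is almost zero.
By \eqref{eq:maps}, so is the image of $x\cup y$ in $H^n(Q_\Gamma\otimes q^*\omega_{\cX'})$.
Proposition \ref{prop:surv} gives $x\cup y=0$.
Hence $H^i(Y,\sO_{\cY}(D)/p)=0$, and the vanishing on $\cY$ follows from Nakayama's lemma.
\end{proof}

\section{Liftability of models}\label{sec:lift}
In this section, $\cX$ is a connected smooth projective $W$-scheme of relative dimension $n$.

Let $L$ be a $\Q$-Cartier $\Q$-divisor on a normal projective birational model of $X$.
We say that a rational top form on $X$ is \textit{$L$-stable} if, for every normal alteration $X'$ of this model on which $L$ is Cartier, it is the trace of an element of $H^0(X',K_{X'}+L)$.
This is the space $\mathbf B^0$ of \cite{BMP}.
The following lemma is well known.

\begin{lem}\label{lem:stable}
Let $Y$ be a normal projective model of $X$ and $B\geq0$ a $\Q$-divisor with $K_Y+B$ $\Q$-Cartier.
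Let $M_0$ be a Cartier divisor, $H$ an ample Cartier divisor, and $M\coloneqq M_0+lH$ with $l\gg0$.
Then every element of $H^0(Y,\tau(Y,B)\otimes\sO_Y(M))$ is $(M-K_Y-B)$-stable.
\end{lem}
\begin{proof}
Enlarging $B$ slightly without changing $\tau\coloneqq\tau(Y,B)$, we may assume that the index of $K_Y+B$ is prime to $p$.
For divisible $e$, put $M_e\coloneqq M+(p^e-1)(M-K_Y-B)$.
By Fujita's vanishing theorem, for $l\gg0$ the Frobenius traces $H^0(\tau\otimes M_e)\to H^0(\tau\otimes M)$ are all surjective.

For an alteration $f\colon X'\to Y$, the image of the trace $f_*\sO_{X'}(K_{X'}-f^*(K_Y+B))\to\sO_Y$ contains $\tau$ by \cite{BST}.
By the Serre vanishing theorem, every element of $H^0(\tau\otimes M_e)$ is therefore a trace from $X'$ when $e\gg0$.
The traces of $f$ and of Frobenius commute, so the assertion follows.
\end{proof}

\begin{lem}\label{lem:liftsec}
Let $N$ be a divisor on $\cX$ and $V\subset H^0(X,lN)$ a subspace which defines a generically finite map and whose elements lift to $\cX$.
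Let $L\leq lN$ be the moving part of $V$ on a model of $X$ where it is free.
Then every $\frac1lL$-stable element $s\in H^0(X,K_X+N)$ lifts to $H^0(\cX,K_{\cX}+N)$.
\end{lem}
\begin{proof}
By duality, $s$ is a map $H^n(\cX,-N)\to k$, and it lifts if it kills the torsion.
Let $\Gamma$ be the normalized blow-up of the base ideal of a lifting of $V$, and $\mathcal L$ the moving part on $\Gamma$.
Then $\mathcal L$ is free and restricts to $L$ on the strict transform of $X$. In particular, it is big.

By Theorem \ref{thm:bhatt} (2), a torsion class $x$ vanishes in $H^n(\Gamma^+,-\frac1l\mathcal L)$, and hence on a finite cover of $\Gamma$.
Let $X'$ be the normalization of a component of the special fiber of this cover that dominates $X$.
Then $x$ vanishes in $H^n(X',-\frac1lL)$.
Since $s$ is a trace from $H^0(X',K_{X'}+\frac1lL)$, it pairs to zero with $x$.
\end{proof}

From now on we assume the hypotheses of Theorem \ref{lift}.
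On a common model $X\xleftarrow{q}\widetilde X\xrightarrow{\pi}Y$, both $q^*(K_X+A)-\pi^*(K_Y+A_Y)$ and $\pi^*A_Y-q^*A$ are effective and $\pi$-exceptional.
Hence $Y$ is canonical. Moreover, for a small rational $\epsilon>0$, it is the ample model of the restrictions of both
\[
D\coloneqq K_{\cX}+(1-\epsilon)A\quad\text{and}\quad D'\coloneqq K_{\cX}+A,
\]
and of their positive combinations.
Since $p>5$, the variety $Y$ is Gorenstein and strongly $F$-regular outside a closed subset of codimension at least three by \cite{ST}.

We fix a sufficiently divisible $r>0$ such that:
\begin{itemize}
\item $rA$ and $r(1-\epsilon)A$ are Cartier and globally generated;
\item $rD_Y$ and $rD'_Y$ are Cartier, and $H^1(Y,jrD_Y)=0$ for all $j>0$;
\item the ring $\mathcal S\coloneqq\bigoplus_{a,b\geq0}H^0(X,arD+brD')$ is generated by $H^0(X,rD)$ and $H^0(X,rD')$.
\end{itemize}
We put $R\coloneqq\bigoplus_jH^0(\cX,jrD)$ and $\overline R\coloneqq\bigoplus_jH^0(Y,jrD_Y)$, so that $R/p\subset\overline R$.

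\begin{prop}\label{prop:tau}
For $j\gg0$, the ring $R/p$ contains $H^0(Y,\tau(Y)\otimes\sO_Y(jrD_Y))$.
\end{prop}
\begin{proof}
Let $H$ be a large multiple of an ample divisor on $\cX$.
We first show that $u\cdot H^0(X,H)$ lifts for every product $u$ of the above generators of $\mathcal S$.
For $u=1$ this follows from the Serre vanishing theorem.

Suppose that $V\coloneqq u\cdot H^0(X,iK_X+H)$ lifts, where $0\leq i<r-1$.
The moving part of $V$ is $iK_X+H$.
By Lemma \ref{lem:stable}, all the elements of $H^0(X,(i+1)K_X+H)$ are $(iK_X+H)$-stable.
Hence $u\cdot H^0(X,(i+1)K_X+H)$ lifts by Lemma \ref{lem:liftsec}.
When $i=r-1$, we first multiply $V$ by the sections of $r(1-\epsilon)A$ or of $rA$ on $\cX$.
The same argument then lifts $u\cdot H^0(X,rD+H)$ and $u\cdot H^0(X,rD'+H)$.
This completes the induction on the length of $u$.
Note that it imposes only finitely many conditions on $H$.

It follows that $D$ is big on the generic fiber.
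So for some multiple $m_1$ of $r$, the divisor $m_1D-H$ has a section which is not divisible by $p$.
Multiplying by it, we obtain a nonzero $c\in H^0(X,m_1D)$ such that every element of $c\,\mathcal S$ lifts.
Let $G$ be the divisor of $c$ on $Y$, and choose $l_0$ with $\tau(Y,\frac1{l_0}G)=\tau(Y)$.

For $j\gg0$, put
\[
N\coloneqq jrD-K_{\cX}=\bigl(jr-\tfrac1\epsilon\bigr)D+\tfrac{1-\epsilon}{\epsilon}D'.
\]
For a sufficiently divisible $l\geq l_0$, the space $V\coloneqq c\cdot H^0(X,lN-m_1D)$ lies in $c\,\mathcal S$. Its moving part is $\pi^*(lN_Y-G)$.
By Lemma \ref{lem:stable}, the elements of $H^0(Y,\tau(Y)\otimes\sO_Y(jrD_Y))$ are $(N_Y-\frac1{l_0}G)$-stable, and hence $(N_Y-\frac1lG)$-stable.
They lift by Lemma \ref{lem:liftsec}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lift}]
Let $Y^\circ\subset Y$ be the strongly $F$-regular locus.
By Proposition \ref{prop:tau}, the ring $R/p$ contains a homogeneous ideal of $\overline R$ whose zero set is $Y\setminus Y^\circ$.
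The rings $R/p$ and $\overline R$ agree after inverting any element of this ideal.
Hence $\Proj R/p^l$ contains an open subscheme $Y^\circ_l$ which is a flat lifting of $Y^\circ$ to $W/p^l$, and $\sO(1)$ is a line bundle on it lifting $rD_Y$.

Since $Y$ is $S_3$, we have $H^i(Y^\circ,jrD_Y)=H^i(Y,jrD_Y)$ for $i=0,1$.
In particular, $H^1(Y^\circ,jrD_Y)=0$ for $j>0$. Thus
\[
R'\coloneqq\bigoplus_{j\geq0}\varprojlim_l H^0(Y^\circ_l,\sO(j))
\]
is degreewise finite free over $W$ with $R'/p=\overline R$.
So $R'$ is a finitely generated domain.
It contains $R$, and $R'/R$ is torsion free because $R/p\to\overline R$ is injective.

We claim that $R=R'$.
The ring $R[1/p]$ is normal, and it is finitely generated by \cite{BCHM}.
By Proposition \ref{prop:tau}, it has the same volume as $R'[1/p]$.
Take $j$ such that $R_j$ generates the $j$-th Veronese subring of $R[1/p]$, and consider the linear system $R_j$ on $\Proj R'[1/p]$.
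A base point, or a degree greater than one, would make the volume of $R[1/p]$ strictly smaller.
Hence $R'[1/p]$ is finite and birational over $R[1/p]$, and the two rings are equal.
The claim follows.

Thus $\cY\coloneqq\Proj R$ has special fiber $Y$.
It is the ample model of the big divisor $D$, so $\cX\dashrightarrow\cY$ is a birational contraction. This proves (1).
If $jK_Y$ is Cartier, then Lemma \ref{lem:depth} shows that $\sO_{\cY}(jK_{\cY})/p$ is invertible.
Hence $K_{\cY}$ is $\Q$-Cartier, and so is $A_{\cY}$.
Now (2) follows from Lemma \ref{lem:neg}, applied to $(1-\epsilon)A$.
\end{proof}

\section{Plurigenera of threefolds}\label{sec:pluri}
In this section, $\cX$ is as in Theorem \ref{pluri}.
By semicontinuity, $X$ is of general type.
Its canonical model $Y$ exists by \cite{HX,Bir}.
The sheaves $\sO_Y(mK_Y)$ are Cohen--Macaulay for all $m\in\Z$ by \cite{ABL,BK}.
By Theorem \ref{lift}, $Y$ is the special fiber of the canonical model $\cY$ of $\cX$. Lemma \ref{lem:depth} gives
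\begin{equation}\label{eq:bc}
\sO_{\cY}(mK_{\cY})/p=\sO_Y(mK_Y)\quad\text{for all }m\in\Z.
\end{equation}

Theorem \ref{main} does not apply to $\cY$, since crepant divisors leave no room for the perturbation in Lemma \ref{lem:N}.
We use the following lemma instead.

\begin{lem}\label{lem:semismall}
Let $h\colon Z'\to Z$ be a projective birational morphism of normal threefolds over an algebraically closed field of characteristic zero.
Then ${}^p\tau_{<0}Rh_*\IC_{Z'}$ is supported on a finite set.
\end{lem}
\begin{proof}
By self-duality, it suffices to show that $Rh_*\IC_{Z'}$ lies in ${}^pD^{\leq0}$ outside a finite set.
Since $h$ is an isomorphism in codimension one on $Z$, we only have to check that the stalk at a general point of a curve lies in degrees $\leq-1$.
The fiber over such a point has dimension at most one.
On this fiber, the cohomology sheaves of $\IC_{Z'}$ lie in degrees $-3$ and $-2$, and the one in degree $-2$ has finite support.
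Hence the cohomology of the fiber lies in degrees $\leq-1$.
\end{proof}

\begin{prop}\label{prop:H1}
We have $H^1(Y,\sO_Y(mK_Y))=0$ for $m\geq2$.
\end{prop}
\begin{proof}
Take $x\in H^2(Y,(1-m)K_Y)$ and $y\in H^1(Y,mK_Y)$.
By the Serre duality, it suffices to show that $x\cup y=0$.

The non-Gorenstein locus of $\cY$ meets $Y$ in a finite set.
Choose an ideal $I$ cosupported on this locus whose normalized blow-up $T_0\to\cY$ makes $\sO_{\cY}(mK_{\cY})$ and $\sO_{\cY}((1-m)K_{\cY})$ invertible modulo torsion.
Write $I\sO_{T_0}=\sO(-F)$.
For a small $\epsilon>0$, the divisor $N'\coloneqq(1-m)K_{\cY}+\epsilon F$ on $T_0$ is anti-ample, and it agrees with a Cartier divisor outside $\Supp F$.
By Lemma \ref{lem:tame} (2), on the normalization $T$ of $T_0$ in a tame extension there is an anti-ample Cartier divisor $N$ with
\[
(1-m)K_{\cY}\ \leq\ N\ \leq\ (1-m)K_{\cY}+F .
\]
Let $h\colon\Gamma\to T$ be a normal projective birational model with a morphism $q\colon\Gamma\to\cX$.
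We have $q^*K_{\cX}\geq K_{\cY}$ on $\Gamma$. Hence Proposition \ref{prop:surv} applies with $\cX'=\cX$, in the form given at the end of the proof of Lemma \ref{lem:N}.

The map $(I\cdot\sO_{\cY}(mK_{\cY}))/p\to\sO_Y(mK_Y)$ has kernel and cokernel of finite length, so it is surjective on $H^1$.
Lift $y$ along it and pull back to $T$.
This gives $y'\in H^1(T/p,M)$, where $M$ is the invertible image of $I\cdot\sO_{\cY}(mK_{\cY})$ on $T$.
By the choice of $N$, we have $h^*(N+M)\leq q^*K_{\cX}$.

By \eqref{eq:bc}, the class $x$ has an image $x'$ in
\[
H^2(Q_\Gamma\otimes h^*N)=H^{-1}\bigl(T_{\bW},\RH(Rh_*\IC_{\Gamma_\eta})\otimes N\bigr).
\]
Put $\cG\coloneqq\RH({}^p\tau_{<0}Rh_*\IC_{\Gamma_\eta})$.
By Proposition \ref{prop:kod} (1), the group $H^{-1}(\cG\otimes N)$ almost surjects onto the group above.
By Lemma \ref{lem:semismall}, $\cG$ is supported at finitely many points of $T/p$.
The class $y'$ vanishes on an affine neighborhood of these points, so cup product with $y'$ is zero on the cohomology of $\cG\otimes N$.
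Hence $x'\cup y'$ is almost zero.

Its image in $H^3(Q_\Gamma\otimes q^*\omega_{\cX})$ is the image of $x\cup y$.
As $3<p-1$, Proposition \ref{prop:surv} gives $x\cup y=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{pluri}]
By \eqref{eq:bc} and Proposition \ref{prop:H1}, the rank of $H^0(\cY,mK_{\cY})$ equals $h^0(Y,mK_Y)$ for $m\geq2$.
The fibers of $\cY$ are the canonical models of the fibers of $\cX$.
So these two numbers are the $m$-th plurigenera of the generic and the special fiber of $\cX$.
Since $H^0(\cX,mK_{\cX})/p$ injects into $H^0(X,mK_X)$, the restriction is surjective.
\end{proof}

\begin{thebibliography}{BCHM10}

\bibitem[ABL22]{ABL} E.~Arvidsson, F.~Bernasconi, and J.~Lacini, \textit{On the Kawamata--Viehweg vanishing theorem for log del Pezzo surfaces in positive characteristic}, Compos. Math. \textbf{158} (2022).

\bibitem[BBS24]{BBS} F.~Bernasconi, I.~Brivio, and L.~Stigant, \textit{Arithmetic and geometric deformations of threefolds}, Bull. Lond. Math. Soc. \textbf{56} (2024).

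\bibitem[BK23]{BK} F.~Bernasconi and J.~Koll\'ar, \textit{Vanishing theorems for threefolds in characteristic $p>5$}, Int. Math. Res. Not. (2023), arXiv:2012.08343.

\bibitem[Bha20]{Bha} B.~Bhatt, \textit{Cohen--Macaulayness of absolute integral closures}, arXiv:2008.08070.

\bibitem[BMP+23]{BMP} B.~Bhatt, L.~Ma, Zs.~Patakfalvi, K.~Schwede, K.~Tucker, J.~Waldron, and J.~Witaszek, \textit{Globally $+$-regular varieties and the minimal model program for threefolds in mixed characteristic}, Publ. Math. IH\'ES \textbf{138} (2023).

\bibitem[BMP+24]{BMP2} \bysame, \textit{Test ideals in mixed characteristic: a unified theory up to perturbation}, arXiv:2401.00615.

\bibitem[BMS18]{BMS} B.~Bhatt, M.~Morrow, and P.~Scholze, \textit{Integral $p$-adic Hodge theory}, Publ. Math. IH\'ES \textbf{128} (2018).

\bibitem[Bir16]{Bir} C.~Birkar, \textit{Existence of flips and minimal models for 3-folds in char $p$}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{49} (2016).

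\bibitem[BCHM10]{BCHM} C.~Birkar, P.~Cascini, C.~D.~Hacon, and J.~M\textsuperscript{c}Kernan, \textit{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. \textbf{23} (2010).

\bibitem[BST15]{BST} M.~Blickle, K.~Schwede, and K.~Tucker, \textit{$F$-singularities via alterations}, Amer. J. Math. \textbf{137} (2015).

\bibitem[Bri23]{Bri} I.~Brivio, \textit{Invariance of plurigenera fails in positive and mixed characteristic}, Math. Z. \textbf{303} (2023).

\bibitem[CTW17]{CTW} P.~Cascini, H.~Tanaka, and J.~Witaszek, \textit{On log del Pezzo surfaces in large characteristic}, Compos. Math. \textbf{153} (2017).

\bibitem[DI87]{DI} P.~Deligne and L.~Illusie, \textit{Rel\`evements modulo $p^2$ et d\'ecomposition du complexe de de Rham}, Invent. Math. \textbf{89} (1987).

\bibitem[EH21]{EH} A.~Egbert and C.~D.~Hacon, \textit{Invariance of certain plurigenera for surfaces in mixed characteristic}, Nagoya Math. J. \textbf{243} (2021).

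\bibitem[EV92]{EV} H.~Esnault and E.~Viehweg, \textit{Lectures on vanishing theorems}, Birkh\"auser, 1992.

\bibitem[HW23]{HW} C.~D.~Hacon and J.~Witaszek, \textit{On the relative minimal model program for fourfolds in positive and mixed characteristic}, Forum Math. Pi \textbf{11} (2023).

\bibitem[HX15]{HX} C.~D.~Hacon and C.~Xu, \textit{On the three dimensional minimal model program in positive characteristic}, J. Amer. Math. Soc. \textbf{28} (2015).

\bibitem[Har98]{Hara} N.~Hara, \textit{A characterization of rational singularities in terms of injectivity of Frobenius maps}, Amer. J. Math. \textbf{120} (1998).

\bibitem[IY26]{IY} R.~Ishizuka and S.~Yoshikawa, \textit{A local-global correspondence for perfectoid purity}, arXiv:2604.25265.

\bibitem[Jia26]{Jiang} X.~Jiang, \textit{Boundedness and Kawamata--Viehweg vanishing for threefolds of Fano type in large characteristic}, arXiv:2611.32354.

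\bibitem[KN22]{KN} T.~Kawakami and M.~Nagaoka, \textit{Pathologies and liftability of Du Val del Pezzo surfaces in positive characteristic}, Math. Z. \textbf{301} (2022).

\bibitem[Kol13]{Kol13} J.~Koll\'ar, \textit{Singularities of the minimal model program}, Cambridge Univ. Press, 2013.

\bibitem[Kol23]{Kol23} \bysame, \textit{Families of stable 3-folds in positive characteristic}, \'Epijournal G\'eom. Alg\'ebrique \textbf{7} (2023).

\bibitem[KM98]{KM} J.~Koll\'ar and S.~Mori, \textit{Birational geometry of algebraic varieties}, Cambridge Univ. Press, 1998.

\bibitem[Min21]{Min} Y.~Min, \textit{Integral $p$-adic Hodge theory of formal schemes in low ramification}, Algebra Number Theory \textbf{15} (2021).

\bibitem[P\u{a}u07]{Paun} M.~P\u{a}un, \textit{Siu's invariance of plurigenera: a one-tower proof}, J. Differential Geom. \textbf{76} (2007).

\bibitem[ST20]{ST} K.~Sato and S.~Takagi, \textit{General hyperplane sections of threefolds in positive characteristic}, J. Inst. Math. Jussieu \textbf{19} (2020).

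\bibitem[Siu98]{Siu} Y.-T.~Siu, \textit{Invariance of plurigenera}, Invent. Math. \textbf{134} (1998).

\bibitem[Tot19]{Tot} B.~Totaro, \textit{The failure of Kodaira vanishing for Fano varieties, and terminal singularities that are not Cohen--Macaulay}, J. Algebraic Geom. \textbf{28} (2019).

\bibitem[Yos26]{Yos} S.~Yoshikawa, \textit{Perfectoid splitting and global $+$-regularity for smooth hypersurfaces}, arXiv:2604.27270.

\end{thebibliography}

\end{document}
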